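\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Vor}{\mathit{Vor}}
\newcommand{\Cut}{\mathit{Cut}}
\newcommand{\Next}{\mathit{Next}}
\newcommand{\Advance}{\mathit{Advance}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\title{A Simple Structure for Incremental Planar\\ Nearest Neighbor Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Iacono and Nekrich that a planar point set can be maintained under insertions so that nearest neighbor queries take $O(\log n)$ time. Our structure is deterministic, uses linear space, and lowers their amortized insertion time from $O(\log^{1+\eps}n)$ to $O(\log n)$. A query walks along a chain of $O(\log n)$ lifted Voronoi diagrams. It carries at most four vertices that certify its current answer, and it spends constant time in each diagram.
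\end{abstract}

\section{Introduction}

A nearest neighbor structure stores a set $S$ of $n$ points, called \emph{sites}, and reports for a query point $q$ a site at minimum distance from $q$. We consider the Euclidean plane, with sites inserted one at a time. Iacono and Nekrich~\cite[Theorem~2 of the full version]{IN25} proved that $O(\log n)$ query time is possible with $O(n)$ space and $O(\log^{1+\eps}n)$ amortized insertion time, for any fixed $\eps>0$. We prove this by a simpler argument, which also removes the $\eps$.

\paragraph*{Previous Work.}
Table~\ref{tab:results} lists the relevant bounds. For a fixed set of sites, a query is a point location in the Voronoi diagram and takes $O(\log n)$ time~\cite{Kir83}. Keeping that diagram up to date is too expensive, since insertions can force $\Omega(\sqrt n)$ amortized changes~\cite{ABIL17}. The logarithmic method of Bentley and Saxe~\cite{BS80} keeps $O(\log n)$ static diagrams instead and searches all of them, in $O(\log^2 n)$ time. Among structures that also allow deletions, that of Agarwal and Matou\v{s}ek~\cite{AM95} has logarithmic query time but $O(n^\eps)$ update time, and those of Chan~\cite{Chan10,Chan20} have polylogarithmic update time but $O(\log^2 n)$ query time.

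In one dimension, fractional cascading~\cite{CG86} removes the cost of repeated searches, but Chazelle and Liu~\cite{CL04} showed that it does not extend to general planar subdivisions. Iacono and Nekrich~\cite{IN25} observed that a query need not be located in every diagram: it is enough to certify that a diagram cannot improve the answer. They obtain such certificates from planar separators at many scales and point location in overlays of convex hulls, and they combine them by a doubling search. A second layer of sampling then reduces the space and the insertion time. Afshani, Nekrich and Staals~\cite{ANS25} used convexity to speed up a related iterated search among lower envelopes of planes. Recently Iacono, Nekrich and Seybold~\cite{INS26} obtained $O(\log n+k)$ query time for the more general problem of reporting $k$ nearest neighbors, with $O(\log^8 n)$ amortized insertion time.

\begin{table}[t]
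\centering
\begin{tabular}{l|ccc}
 & \bf Query & \bf Insert & \bf Delete\\ \hline
Bentley and Saxe 1980~\cite{BS80} & $O(\log^2 n)$ & $O(\log^2 n)$ & --\\
Agarwal and Matou\v{s}ek 1995~\cite{AM95} & $O(\log n)$ & $O(n^\eps)$ & $O(n^\eps)$\\
Chan 2020~\cite{Chan20} & $O(\log^2 n)$ & $O(\log^2 n)$ & $O(\log^4 n)$\\
Iacono and Nekrich 2025~\cite{IN25} & $O(\log n)$ & $O(\log^{1+\eps}n)$ & --\\
Iacono, Nekrich and Seybold 2026~\cite{INS26} & $O(\log n)$ & $O(\log^8 n)$ & --\\
Theorem~\ref{thm:main} & $O(\log n)$ & $O(\log n)$ & --
\end{tabular}
\caption{Bounds for finding one nearest neighbor. Update times are amortized.}
\label{tab:results}
\end{table}

\paragraph*{Our Results.}
We obtain a deterministic insertion-only structure with $O(n)$ space, $O(\log n)$ worst-case query time and $O(\log n)$ amortized insertion time. We do not treat the semi-online and persistent variants that are also studied in~\cite{IN25}.

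The idea is as follows. Each Voronoi diagram lifts to a convex polytope in $\mathbb R^3$, and the best answer found so far lifts to a point $z$ of the current polytope. We never locate $z$. We only keep a \emph{witness}: at most four vertices whose convex hull contains $z$. A closer site would cut $z$ off, so it would cut off one of these vertices, and we can precompute which sites do that. To move to the next polytope, we slide each of the vertices toward $z$ until it lies in that polytope. Sliding points toward $z$ keeps $z$ in their convex hull, and this yields a new witness in constant time.

Several ingredients are borrowed. From~\cite{IN25} we take the plan of adding samples of the larger Bentley--Saxe sets to the smaller ones and searching from small to large with certificates. Sampling by deleting independent low-degree vertices is due to Kirkpatrick~\cite{Kir83} and to Dobkin and Kirkpatrick~\cite{DK85}. Witnesses, their use for finding conflicting planes, and their updating across a Dobkin--Kirkpatrick step come from Chan's algorithm for intersecting two convex polyhedra~\cite{Chan16}. Lemmas~\ref{lem:transfer}, \ref{lem:thin} and~\ref{lem:subset} adapt his technique, and we prove them in full. Our contribution is to use witnesses at query time, along a chain of sets that alternately shrinks and grows. Beyond textbook facts we need only the linear-time merging of Voronoi diagrams, which~\cite{IN25} also uses. It affects only the insertion time, which would be $O(\log^2 n)$ without it.

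\section{The Insertion-Only Structure}

In \S\ref{sec:overview} we describe the structure and the query, treating one function, $\Advance$, as a black box. We implement this function in \S\ref{sec:advance}, construct the pointers it follows in \S\ref{sec:bridges}, and handle insertions in \S\ref{sec:insert}.

\subsection{Overview}\label{sec:overview}

We work on a real RAM. Sites are distinct, and if several are nearest to $q$, any of them may be reported. None of our arguments requires general position.

\paragraph*{Voronoi diagrams.}
For a nonempty set $A$ of sites, $\Vor(A)$ is its Voronoi diagram. Two sites are \emph{neighbors} in the Delaunay graph $G(A)$ if their cells share an edge. We use the following textbook properties (see, e.g.,~\cite{BCKO08}). The diagram has size $O(|A|)$, and $G(A)$ is planar and connected. The cell of $p$ consists of the points that are at least as close to $p$ as to each neighbor of $p$. If $p$ is deleted, its cell is divided among its neighbors. We also use the following result.

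\begin{fact}[Kirkpatrick~\cite{Kir79}; see also~\cite{Cha92,Chan16}]\label{fact:merge}
Given $\Vor(A)$ and $\Vor(B)$ for disjoint planar sets $A$ and $B$, one can compute $\Vor(A\cup B)$ deterministically in $O(|A|+|B|)$ time.
\end{fact}

\paragraph*{Lifting.}
For a site $p$ and a point $x\in\mathbb R^2$ let
\[ h_p(x)=\|x-p\|^2-\|x\|^2=\|p\|^2-2\,p\cdot x . \]
This function is affine in $x$, and a site nearest to $q$ is one that minimizes $h_p(q)$. We say that $p$ \emph{cuts} the point $(x,t)\in\mathbb R^2\times\mathbb R$ if $h_p(x)<t$. The points not cut by $p$ form a closed halfspace. For nonempty $A$ define the convex polytope
\[ P(A)=\bigl\{(x,t) : x\in[-M,M]^2,\ -M^2\le t\le h_p(x)\text{ for all }p\in A\bigr\}. \]
Here $M$ is so large that the interior of the square $[-M,M]^2$ contains all sites, query points and Voronoi vertices that ever occur, and every $h_p$ exceeds $-M^2$ on the square.\footnote{The value of $M$ need not be known. Every test involving $M$ asks for the sign of a polynomial in $M$ of bounded degree, and we answer with the sign of its leading coefficient. Any finite sequence of operations then runs exactly as it would for all sufficiently large real $M$.}

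The facets of $P(A)$ are a floor, four walls, and one facet for each site, which projects onto the Voronoi cell of that site clipped to the square. So $P(A)$ and $\Vor(A)$ can be computed from each other in linear time. The four corners of the floor are vertices of every $P(A)$. Note that $B\subseteq A$ implies $P(A)\subseteq P(B)$.

\paragraph*{Witnesses and bridges.}
An \emph{$A$-witness} for a point $z$ is a set of at most four vertices of $P(A)$ whose convex hull contains $z$. By Carath\'eodory's theorem, any set of vertices whose hull contains $z$ includes a witness. If the set has constant size, we can \emph{extract} the witness in constant time by trying all subsets.

A \emph{bridge} $A\to B$ stores two sets with each vertex $w$ of $P(A)$:
\begin{itemize}
\item $\Cut(w)$, the set of all sites of $B$ that cut $w$. It is required to have at most one element.
\item $\Next(w)$, a set of at most $27$ vertices of $P(B)$ such that, for every $z\in P(B)$, the closed segment $\overline{zw}$ meets $\conv\Next(w)$.
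\end{itemize}
If $B\subseteq A$, then $w\in P(B)$. In that case $\Cut(w)$ is empty, and any $B$-witness for $w$ can serve as $\Next(w)$.

\paragraph*{The chain.}
Let $f=\lfloor\log_2 n\rfloor$. We partition $S$ into $S_0,\dots,S_f$ according to the binary representation of $n$, so that $|S_i|\in\{0,2^i\}$ and $S_f\ne\emptyset$. To \emph{thin} a set of two or more sites is to delete at least a $1/48$ fraction of them, but not all; \S\ref{sec:bridges} says which ones. Let $T_f=S_f$. For $i=f-1,\dots,0$, obtain $R_i$ from $T_{i+1}$ by thinning for as long as more than $2^i$ sites remain, and let
\[ T_i=S_i\cup R_i . \]
All $T_i$ and $R_i$ are nonempty, and $|T_i|\le 2^{i+1}$. Since $|T_{i+1}|\le 4\cdot 2^i$, only $O(1)$ thinnings lead from $T_{i+1}$ to $R_i$. Listing these sets together with the intermediate results of thinning gives the chain
\[ T_0\supseteq R_0\subseteq\dots\subseteq T_1\supseteq R_1\subseteq\dots\subseteq T_2\supseteq\ \cdots\ \subseteq T_f . \]
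We rename its members $A_0,\dots,A_m$. Then $m=O(\log n)$, $|A_0|\le2$, and $A_0\cup\dots\cup A_m=S$. The data structure consists of the polytopes $P(A_k)$, a bridge $A_k\to A_{k+1}$ for each $k<m$, and the diagrams of the nonempty $S_i$.

\paragraph*{The advance function: definition.}
Fix a query point $q$. A \emph{state for $k$} is a pair $(p,W)$ in which $p$ is a site of $A_0\cup\dots\cup A_k$ nearest to $q$, and $W$ is an $A_k$-witness for $(q,h_p(q))$. The site $p$ need not belong to $A_k$. The function $\Advance$ turns a state for $k<m$ into a state for $k+1$ in constant time.

\paragraph*{The query procedure.}
We find a site $p$ of $A_0$ nearest to $q$. Then $(q,h_p(q))\in P(A_0)$, so we can extract a witness for this point from the $O(1)$ vertices of $P(A_0)$. This is a state for $0$. We call $\Advance$ $m$ times and report the site of the final state. By the definition of a state, this is a nearest neighbor of $q$ in $S$. The running time is $O(\log n)$.

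\subsection{The advance function}\label{sec:advance}

The following lemma carries a witness over a bridge. We use it both to answer queries and to build bridges.

\begin{lemma}\label{lem:transfer}
Given a bridge $A\to B$, a point $z\in P(B)$ and an $A$-witness $W$ for $z$, we can find a $B$-witness for $z$ in constant time.
\end{lemma}

\begin{proof}
Let $U=\bigcup_{w\in W}\Next(w)$. This set has constant size, so it suffices to show that $z\in\conv U$. For each $w\in W$, the definition of a bridge gives a point
\[ w'=z+\lambda_w(w-z)\in\conv U,\qquad 0\le\lambda_w\le1 . \]
If some $\lambda_w$ is zero, then $z=w'$ and we are done. Otherwise write $z$ as a convex combination $\sum_{w\in W}\alpha_w w$. Then
\[ \sum_{w\in W}\frac{\alpha_w}{\lambda_w}\,(w'-z)=\sum_{w\in W}\alpha_w(w-z)=0 . \]
The coefficients $\alpha_w/\lambda_w$ are nonnegative and not all zero. Hence $z$ is a convex combination of the points $w'$, and $z\in\conv U$.
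\end{proof}

\begin{lemma}\label{lem:advance}
$\Advance$ can be implemented in constant time.
\end{lemma}

\begin{proof}
Let $(p,W)$ be a state for $k$ and let $z=(q,h_p(q))$. Let $p'$ be a site nearest to $q$ among the at most five sites in $\{p\}\cup\bigcup_{w\in W}\Cut(w)$.

Any site of $A_{k+1}$ that is strictly closer to $q$ than $p$ cuts $z$. Since $z\in\conv W$, it cuts some $w\in W$, and so it belongs to $\Cut(w)$. Thus $p'$ is nearest to $q$ in $A_0\cup\dots\cup A_{k+1}$. In particular, the point $z'=(q,h_{p'}(q))$ lies in $P(A_{k+1})$.

The point $z'$ also lies on the vertical segment from $z$ to the floor. We can therefore extract an $A_k$-witness for $z'$ from $W$ and the four corners of the floor. Lemma~\ref{lem:transfer} turns it into an $A_{k+1}$-witness $W'$, and $(p',W')$ is a state for $k+1$.
\end{proof}

\subsection{Building the bridges}\label{sec:bridges}

In this subsection every input set comes with its polytope. Call a proper subset $I$ of $A$ \emph{removable from $A$} if it is independent in $G(A)$ and each of its sites has at most $23$ neighbors.

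\begin{lemma}\label{lem:indep}
Let $B\subseteq A$ and $|B|\ge2$. In $O(|A|)$ time we can find a set $I$ of at least $|A|/48$ sites such that $I$ is removable from $A$ and $I\cap B$ is removable from $B$.
\end{lemma}

\begin{proof}
By planarity, the graph $G(A)\cup G(B)$ on the vertex set $A$ has fewer than $6|A|$ edges. So at least half of its vertices have degree at most $23$. Choose a maximal independent set $I$ among these greedily. Each choice eliminates at most $24$ candidates, so $|I|\ge|A|/48$. Both $G(A)$ and $G(B)$ have an edge, so $I$ contains neither all of $A$ nor all of $B$.
\end{proof}

To thin $A$, we delete the set $I$ given by this lemma with $B=A$.

\begin{lemma}\label{lem:thin}
Let $I$ be removable from $A$ and let $A'=A\setminus I$. In $O(|A|)$ time we can compute $P(A')$ and bridges $A'\to A$ and $A\to A'$.
\end{lemma}

\begin{proof}
Inside the clipped cell of each $p\in I$, draw the Voronoi diagram of the neighbors of $p$. This takes constant time per cell. These neighbors all belong to $A'$, so every face of the resulting subdivision is labeled with its nearest site in $A'$. Erase the edges that separate faces with the same label, and then fuse each straight path whose inner vertices have degree two into a single edge. This gives the clipped $\Vor(A')$, and hence $P(A')$, in linear time.

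\emph{The bridge $A'\to A$.} Let $w=(x,t)$ be a vertex of $P(A')$. If no site of $A$ cuts $w$, then $w\in P(A)\subseteq P(A')$. So $w$ is also a vertex of $P(A)$, and we let $\Next(w)=\{w\}$.

Suppose that $p\in A$ cuts $w$. Then $p\in I$. Every neighbor $r$ of $p$ is in $A'$, so $h_p(x)<t\le h_r(x)$. Hence $x$ is interior to the cell of $p$ in $\Vor(A)$. This shows that $p$ is the only site cutting $w$, and that we can find all the sets $\Cut(w)$ by testing each $p\in I$ against the $O(1)$ vertices of $P(A')$ over its cell. Let $\Next(w)$ be the vertex set of the facet of $p$ in $P(A)$, which has at most $23+4$ elements. For any $z\in P(A)$, both $z$ and $w$ satisfy all the inequalities defining $P(A)$, except that $w$ violates the inequality of $p$. So $\overline{zw}$ meets the plane $t=h_p(x)$ in a point of $P(A)$, that is, in a point of this facet.

\emph{The bridge $A\to A'$.} We need an $A'$-witness for each vertex $w$ of $P(A)$. At least three facets surround $w$, and cyclically consecutive ones share an edge. Since $I$ is independent, at least two of these facets do not belong to sites of $I$. Their planes are distinct and still support $P(A')$. Thus $w$ is either a vertex of $P(A')$, and is its own witness, or it is interior to an edge of $P(A')$, whose two endpoints are a witness. That edge is one of the four vertical edges or else the edge into which $w$ was fused above, so we can record its endpoints during the construction.
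\end{proof}

It remains to bridge from $T_i$ to $R_i$. We do this for an arbitrary subset, by deleting sites from both sets at once.

\begin{lemma}\label{lem:subset}
If $\emptyset\ne B\subseteq A$, then a bridge $A\to B$ can be computed in $O(|A|)$ time.
\end{lemma}

\begin{proof}
We need a $B$-witness for each vertex $w$ of $P(A)$. If $|B|=1$, we extract it from the eight vertices of $P(B)$. Otherwise take $I$ from Lemma~\ref{lem:indep}, and let $A'=A\setminus I$ and $B'=B\setminus I$, so that $\emptyset\ne B'\subseteq A'$. Build the three bridges
\[ A\to A'\to B'\to B , \]
the outer two by Lemma~\ref{lem:thin} and the middle one recursively. A vertex $w$ of $P(A)$ lies in all four polytopes, and $\{w\}$ is an $A$-witness for it. Three applications of Lemma~\ref{lem:transfer} give a $B$-witness for $w$ in constant time. The auxiliary polytopes and bridges are then discarded. The work outside the recursive call is $O(|A|)$, and $|A'|\le\frac{47}{48}|A|$, so the total is $O(|A|)$.
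\end{proof}

\subsection{Insertion time}\label{sec:insert}

\emph{Level $i$} consists of $\Vor(S_i)$, the polytopes of the chain from $T_i$ up to but excluding $T_{i+1}$, and the bridges leaving them. Level $f$ is just $\Vor(S_f)$ and $P(T_f)$. Level $i$ depends only on $S_i,\dots,S_f$, and no higher level points into it.

\begin{lemma}\label{lem:level}
Given $\Vor(S_i)$ and the higher levels, level $i$ can be built in $O(2^i)$ time and space.
\end{lemma}

\begin{proof}
This is clear for $i=f$. For $i<f$, all sets involved have at most $2^{i+2}$ sites. A constant number of applications of Lemmas~\ref{lem:indep} and~\ref{lem:thin} give the polytopes and bridges of $R_i\to\dots\to T_{i+1}$. The set $R_i\subseteq S_{i+1}\cup\dots\cup S_f$ is disjoint from $S_i$, so Fact~\ref{fact:merge} gives $P(T_i)$; if $S_i$ is empty, we copy $P(R_i)$ instead. Lemma~\ref{lem:subset} gives the bridge $T_i\to R_i$.
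\end{proof}

Summing over the levels shows that the space is $O(n)$.

Insertions follow the logarithmic method~\cite{BS80}. To insert $p$, let $j$ be the least index with $S_j=\emptyset$, opening a new level if there is none. Replace $S_j$ by $\{p\}\cup S_0\cup\dots\cup S_{j-1}$ and empty the lower sets. We obtain $\Vor(S_j)$ by merging the diagrams of $\{p\},S_0,\dots,S_{j-1}$ in this order. We then rebuild levels $j,j-1,\dots,0$. By Fact~\ref{fact:merge} and Lemma~\ref{lem:level}, both costs are geometric sums bounded by $O(2^j)$. Among the first $n$ insertions, each index $j\le\log_2 n$ occurs at most $n/2^j$ times, so these insertions take $O(n\log n)$ time in total. Together with the query procedure of \S\ref{sec:overview} and Lemma~\ref{lem:advance}, this proves our result.

\begin{theorem}\label{thm:main}
A set of $n$ points in the plane can be maintained deterministically in $O(n)$ space so that an insertion takes $O(\log n)$ amortized time and a nearest neighbor query takes $O(\log n)$ worst-case time.
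\end{theorem}

\end{document}
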